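\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coroll}[lemma]{Corollary}
\newtheorem*{thm*}{Theorem}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\m}{\mathfrak m}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}

\title{Modules over the quantum torus and a criterion for finite presentation of abelian-by-polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $G$ be a finitely generated group with an abelian normal subgroup $M$ such that $H=G/M$ is polycyclic. This paper determines when $G$ is finitely presented.

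For abelian $H$ the answer is due to Bieri and Strebel \cite{BS}: a certain set of real characters of $H$, defined by the module $M$, must contain no pair $\pm\chi$. They also showed that a metabelian group is finitely presented as soon as it is of type $FP_2$, or is a quotient of a finitely presented group without non-abelian free subgroups.

Beyond the metabelian case, necessary conditions and sufficient conditions have been found separately. Robinson and Strebel \cite{RS} constructed finitely presented examples in which $H$ is a Heisenberg group. Strebel \cite{Str} gave a sufficient condition for split extensions with $H$ nilpotent, and Groves and Strebel \cite{GS} used it to realise every finitely generated nilpotent group of class two as a Fitting quotient. In the other direction, Brookes, Roseblade and Wilson \cite{BRW} and Brookes \cite{Br} proved that a finitely presented $G$ is virtually nilpotent-by-(nilpotent of class at most two). Brookes and Groves \cite{BG} then described the quantum tori which have strongly holonomic modules. They deduced that if $H$ is torsion-free of class two and $G$ is finitely presented and subdirectly irreducible, then the Fitting quotient of $G$ is virtually a central product of Heisenberg and cyclic groups. They expected the same conclusion for quotients of finitely presented groups without non-abelian free subgroups.

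To obtain a condition which is both necessary and sufficient we use characters of subgroups of $H$. For $H$ of class two, the characters below are an integral version of coadjoint orbits.

\begin{defin}
A {\rm stable character} of $H$ is a non-zero homomorphism $\xi\colon K\to\R$, where $H'\le K\le H$ and
$$K=\{k\in H:\xi([k,h])=0\text{ for all }h\in H\}.$$
We write $\xi\in\Delta(M)$ if some finitely generated additive subgroup $U$ of $M$ is not contained in the sum of the subgroups $Uk$ with $\xi(k)>0$. The module $M$ is {\rm tame} if $H$ has a subgroup $H_0$ of finite index such that
\begin{enumerate}
\item[{\rm(T1)}] $\gamma_3(H_0)$ acts nilpotently on $M$;
\item[{\rm(T2)}] there is no stable character $\xi$ of $H_0$ with $\xi,-\xi\in\Delta(M)$.
\end{enumerate}
\end{defin}

By a {\it small cover} of $G$ we mean a group which maps onto $G$, is of type $FP_2$ over some non-zero commutative ring, and has no non-abelian free subgroup.

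\begin{thm*}[Theorem \ref{main}]
The group $G$ is finitely presented if and only if $M$ is tame. If $H$ is nilpotent, the following are equivalent:
\begin{enumerate}
\item $G$ is finitely presented;
\item $G$ is of type $FP_2$ over some non-zero commutative ring;
\item $G$ has a small cover;
\item $M$ is tame.
\end{enumerate}
\end{thm*}

Thus the Bieri--Strebel theorem extends to all abelian-by-nilpotent groups, split or not. The expectation of Brookes and Groves is correct (Corollary \ref{conj}), because the groups in question are themselves finitely presented. Characters of $H$ alone do not suffice for the criterion, as an example at the end of the paper shows.

One case is left open. For general polycyclic $H$ we prove the equivalence of (2) and (3) with (1) only when some subgroup of finite index satisfies (T1).

Section 2 contains preliminary results. Section 3 proves an estimate for submodules of free modules in norms with convex weights; it draws on Gr\"obner bases and on the weighted estimates of complex analysis. Section 4 uses the estimate to divide $H$ into two parts, neither of which spans $M$, and so to find free subgroups. Section 5 proves that tameness is sufficient, by developing the inductions of \cite{BS} and \cite{Str}. Section 6 completes the proof, using the structure theorem of \cite{BG} for quantum tori.

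\section{Definitions and preliminary results}

Modules are right modules, $[g,h]=g^{-1}h^{-1}gh$, and $h(X)$ is the Hirsch length of $X$. A {\it character} is a homomorphism to $\R$. We use freely Hall's theorems \cite{H54} that $\Z H$ is Noetherian and that finitely generated abelian-by-polycyclic groups satisfy the maximal condition on normal subgroups. The existence of a small cover passes to quotients and to subgroups of finite index.

The letter $U$ denotes a finitely generated additive subgroup of $M$, and $US=\sum_{s\in S}Us$ for $S\subseteq H$. A {\it relation} is a finite set $S$ with $U\subseteq US$. We use the notation $\xi\in\Delta(M)$ for a non-zero character $\xi$ of any subgroup $K$. We write $K_+$ and $K_{\ge t}$ for the subsets where $\xi>0$ and $\xi\ge t$. For $x\in(\Z K)^k$, we let $\xi(x)$ be the least value of $\xi$ on the support of $x$, with $\xi(0)=\infty$.

A {\it top pair} is a pair $\pm\chi\in\Delta(M)$ of characters of $H$ itself. If there is no top pair then, by compactness of the sphere, for each $U$ there are a finite family $\cS_0$ of relations and $c>0$ such that
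\begin{equation}\label{top}
\parbox{11cm}{for every character $\chi$ of $H$, some $S\in\cS_0$ has either $\chi\ge c|\chi|$ on $S$ or $\chi\le-c|\chi|$ on $S$.}
\end{equation}

Let $P$ be a cancellative monoid graded by $\N^d$. Suppose that its part of degree zero is a polycyclic group $P_0$ and that each homogeneous part is a coset $P_0p=pP_0$. Fix an injective additive {\it weight} $w\colon\N^d\to[0,\infty)$; only finitely many degrees have weight below a given bound. For a submodule $I$ of $(\Z P)^k$, let $J_\alpha$ consist of the components of degree $\alpha$ of those elements of $I$ which have no component of greater weight.

\begin{lemma}\label{lead}
There is a finite set of degrees $\beta$ such that each $J_\alpha$ equals $J_\beta p$ for one of these $\beta$ and some $p\in P$.
\end{lemma}
\begin{proof}
The ring $\Z P$ is an iterated skew polynomial ring over $\Z P_0$, and so is Noetherian. Hence $\bigoplus J_\alpha$ is generated in degrees with all coordinates at most $N$, say. Take $\beta_i=\min(\alpha_i,N)$.
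\end{proof}

\begin{lemma}\label{AR}
Let $\xi$ be a character of a polycyclic group $K$ and $I$ a submodule of $(\Z K)^k$. There are $g_1,\dots,g_m\in I$ such that each $x\in I$ is a sum $\sum g_iy_i$ with $y_i\in\Z K$ and $\xi(y_i)\ge\xi(x)$.
\end{lemma}
\begin{proof}
Let $P$ be generated by $P_0=\ker\xi$ and a basis of $K/P_0$ on which $\xi<0$, and take $w=-\xi$. Apply Lemma \ref{lead} to $I\cap(\Z P)^k$, and choose elements $g_i$ of this module whose leading components generate the finitely many $J_\beta$ over $\Z P_0$. After multiplying by an element of $K$ we may assume that $x\in(\Z P)^k$. Now remove the leading component of $x$ repeatedly, by subtracting homogeneous multiples of the $g_i$. The process stops, and no multiplier has weight greater than $-\xi(x)$.
\end{proof}

\begin{lemma}\label{delta}
Let $\xi$ be a non-zero character of $K\le H$.
\begin{enumerate}
\item If $U\subseteq UK_+$ then $U\subseteq UK_{\ge t}$ for all $t$, and $U_0\subseteq U_0K_+$ for all $U_0\le U$.
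\item If $N$ is a submodule, then $\xi\in\Delta(M)$ if and only if $\xi\in\Delta(N)\cup\Delta(M/N)$.
\item If $K_1$ has finite index in $K$, then $\xi\in\Delta(M)$ if and only if $\xi|_{K_1}\in\Delta(M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion follows by iterating a relation. Generators of $U$ define a map $(\Z K)^k\to UK$. Lemma \ref{AR}, applied to the inverse image of $U_0K$, gives $c$ with $U_0K\cap UK_{\ge t}\subseteq U_0K_{\ge t-c}$ for all $t$. This proves (1).

For the non-trivial part of (2), suppose that $\xi\notin\Delta(N)\cup\Delta(M/N)$. Then $U\subseteq UK_++U_1$ with $U_1\le N$ finitely generated. So $U+U_1\subseteq(U+U_1)K_+$, and (1) applies. For (3), write $K=TK_1$ with $T$ finite and $1\in T$. If $U\subseteq UK_+$ then (1) gives $UT\subseteq UT(K_1)_+$, and (1) applies again. The converse is clear.
\end{proof}

In particular, if $\xi\in\Delta(M)$ then $U\not\subseteq UK_+$ for every sufficiently large $U$.

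We next state the results on quantum tori that we need. Let $FA$ be a crossed product of a central field $F$ with a free abelian group $A$ of rank $n$, and let $N\ne0$ be a finitely generated $FA$-module. Its Gelfand--Kirillov dimension $\dim N$ is the largest rank of a subgroup $B$ for which $N$ is not $FB$-torsion. The module is {\it impervious} if no non-zero submodule is induced from a subgroup of infinite index.

\begin{prop}[Brookes; Brookes and Groves]\label{qt}\leavevmode
\begin{enumerate}
\item $\dim N=n-\rk B$ for some $B\le A$ with $FB$ commutative.
\item If $F$ is the centre of $FA$ and $N$ is impervious, then $N$ is torsion-free over every commutative $FB$. Hence $2\dim N\ge n$.
\item If in addition $2\dim N=n$, then $A$ has a subgroup $A_1\oplus\dots\oplus A_t$ of finite index such that the $FA_i$ commute with each other, each has centre $F$, and the commutators of elements of $A_i$ generate an infinite cyclic subgroup of $F^\times$.
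\end{enumerate}
\end{prop}

Parts (1) and (2) are Theorems 3 and 4 of \cite{Br}, and (3) is Theorem 4.2 of \cite{BG}.

Let $Z$ be central in $H$. We call a non-zero module $N$ {\it prime over $Z$} if $\Z Z$ acts through a domain $R$ over which $N$ is torsion-free. If $F$ is the field of fractions of $R$, then $\widehat N=N\otimes_RF$ is a module for a crossed product $F(H/Z)$. Every finitely generated module has a finite series with prime factors.

\begin{prop}\label{nil}
Let $H$ be nilpotent, let $X\le H$, and let $N$ be a finitely generated $\Z H$-module.
\begin{enumerate}
\item If $N$ is prime over $Z\le X$ and $V$ is a finitely generated $\Z X$-submodule, then $V\cap N\m=V\m$ for some maximal ideal $\m$ of $R$.
\item If $H$ has class at most two, $N$ has prime exponent $p$, $N\wedge N$ is finitely generated over $H$, and $N$ contains a copy of $\Fp X$, then $2h(X)\le h(H)$.
\end{enumerate}
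\end{prop}

Part (1) is generic flatness: use \cite[Lemma 9]{Seg} for $V\le V\Z H$, and \cite{H59} for $N/V\Z H$. Part (2) combines the lower bound on Krull dimension from \cite{Smi} and \cite[Theorem G]{Seg} with the upper bound of \cite[Lemma 3]{Brex}, as in the proof of \cite[Lemma 5.2]{BG}.

\section{Weighted norms and local decompositions}

In this section $H'\le K\le H$, the group $A=H/K$ is free abelian of rank $n$, and $\xi$ is an $H$-invariant character of $K$. We give $A_\R=A\otimes\R$ a Euclidean norm, and use the same letter for an element of $H$ and its image in $A$. The group $H/\ker\xi$ is torsion-free of class at most two. Using logarithmic coordinates on it, we extend $\xi$ to a function on $H$ such that
\begin{equation}\label{bch}
\xi(gh)=\xi(g)+\xi(h)+\omega(g,h),\qquad\omega(g,h)=\tfrac12\xi([g,h]).
\end{equation}
Here $\omega$ is an alternating form on $A_\R$, possibly degenerate.

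For $x\in(\Z H)^k$, let $x_a$ be the part of $x$ supported in the coset $a\in A$. For $f\colon A_\R\to\R$ put
$$\|x\|_f=\sum_{a\in A}e^{f(a)-\xi(x_a)}.$$
We write $\|x\|_\Lambda$ when $f=\Lambda|a|^2$. By (\ref{bch}),
$$\|xh\|_f=\|x\|_{f^h},\qquad\text{where }f^h(a)=f(a+h)-\xi(h)-\omega(a,h).$$
Let $\cF(\kappa,\Lambda)$, for $0<\kappa\le\Lambda$, be the class of $C^2$ functions whose Hessian has all its eigenvalues in $[\kappa,\Lambda]$. It is closed under $f\mapsto f^h$. If $Df(a)=\nabla f(a)-\omega(\cdot,a)$, then $\nabla f^h(0)=Df(h)$. The map $Df$ is Lipschitz, uniformly over the class, and
\begin{equation}\label{mono}
(Df(a)-Df(b))\cdot(a-b)\ge\kappa|a-b|^2.
\end{equation}

Fix a submodule $I$ of $(\Z H)^k$. The {\it diameter} of an element is that of the image of its support in $A$. Given $r$, a {\it decomposition} of $x\in I$ is an expression of $x$ as a finite sum of elements of $I$ of diameter at most $r$, called {\it pieces}. Its {\it cost} is the sum of the norms of the pieces, and $\mu_f(x)$ is the infimum of the costs. Thus $\mu_f(x)\ge\|x\|_f$, and increasing $r$ does not increase $\mu_f$.

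We begin with a crude bound, in which the weight changes.

\begin{lemma}\label{crude}
For a suitable $r$ and every $\Lambda\ge0$ there are $\Lambda_0>\Lambda$ and $C_0$ with the following property. Each $x\in I$ can be written as $x'+x''$, where $x',x''\in I$, $x'$ is supported in $K$, and $\mu_\Lambda(x'')\le C_0\|x^+\|_{\Lambda_0}$. Here $x^+$ is the part of $x$ supported outside $K$. Consequently $\mu_\Lambda(x)\le(2C_0+1)\|x\|_{\Lambda_0}$.
\end{lemma}
\begin{proof}
Let $a_1,\dots,a_d$ generate $A$ as a monoid, and let $P$ consist of the $(h,\alpha)\in H\times\N^d$ such that $h$ has image $\sum\alpha_ia_i$. Choose a weight which is at least $\max(1,|a_i|)$ on the $i$th generator. Let $\tilde I$ be the inverse image of $I$ in $(\Z P)^k$.

There are $c,C>0$ such that each $y\in J_\alpha$, with $\alpha\ne0$, is the leading component of some $\tilde y\in\tilde I$ with these properties: it has bounded diameter, its other components have weight at most $w(\alpha)-c$, and
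$$\xi(\tilde y)\ge\xi(y)-Cw(\alpha).$$
To see this, write $y=y'p$ with $y'\in J_\beta$ as in Lemma \ref{lead}. Express $y'$ by the generators of $J_\beta$ given by Lemma \ref{AR}, replace these by fixed lifts in $\tilde I$, and multiply by $p$. By (\ref{bch}), the last step changes differences between values of $\xi$ by $O(w(\alpha))$.

Fix $\Lambda_1>\max(\Lambda,C/c)$. Lift $x$ to $\tilde I$, using for each $a\in A$ a degree of weight at most $c_1|a|$, where $c_1\ge1$ is a constant. Let $\nu$ be the minimum of $\xi(x_\alpha)-\Lambda_1w(\alpha)^2$ over $\alpha\ne0$. Then $e^{-\nu}\le\|x^+\|_{\Lambda_0}$ with $\Lambda_0=c_1^2\Lambda_1$.

Subtract elements $\tilde y$, in order of decreasing weight, until only degree zero remains. This never decreases $\nu$, since $w(\alpha)^2-w(\alpha')^2\ge cw(\alpha)$ whenever $w(\alpha')\le w(\alpha)-c$. The element subtracted in degree $\alpha$ gives a piece whose $\Lambda$-norm is at most a constant times
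$$\exp\bigl(-\nu+(\Lambda-\Lambda_1)w(\alpha)^2+Cw(\alpha)\bigr).$$
Sum over $\alpha$.
\end{proof}

Given $\kappa$ and $\Lambda_0$, choose a smooth radial function $\theta\ge0$ which equals $2\Lambda_0|a|^2$ for $|a|\le2$, is constant for large $|a|$, and has Hessian at least $-\kappa/2$. This is arranged by letting the radial derivative fall slowly to zero. Put $\Theta=\max\theta$ and $\theta_R(a)=R^2\theta(a/R)$. The bounds on the Hessian of $\theta_R$ do not depend on $R$.

\begin{prop}\label{est}
Given $I$ and $0<\kappa\le\Lambda$, there are $r$ and $C$ such that $\mu_f(x)\le C\|x\|_f$ for all $x\in I$ and all $f\in\cF(\kappa,\Lambda)$.
\end{prop}
\begin{proof}
We use induction on $n$; the case $n=0$ is trivial. Take $\Lambda_0$ from Lemma \ref{crude}, and $\theta$ as above. Choose a class $\cF'=\cF(\kappa/2,\Lambda')$ containing $f+t\theta_R$ for all $f\in\cF(\kappa,\Lambda)$, $0\le t\le1$ and $R>0$. By (\ref{mono}), $Df$ has a zero. So, after translating $f$ and subtracting a constant, we need only consider $f$ with $f(0)=0$ and $|\nabla f(0)|\le c_0$, where $c_0$ depends only on the class.

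\medskip\noindent{\it Step 1. There are $r$ and $C_1$ such that, for each $L$, there is $T$ with the following property. If $f\in\cF'$, $|\nabla f(0)|\ge T$ and $x\in I$ is supported in $|a|\le L$, then $\mu_f(x)\le C_1\|x\|_f$.}

Put $\ell=\nabla f(0)$. By compactness it is enough to treat $\ell$ in a conical neighbourhood of a given unit vector $\chi$, provided that the neighbourhood, $r$ and $C_1$ do not depend on $L$.

Let $H_\chi\le H$ be the kernel of $h\mapsto\chi\cdot h$. Let $P$ be generated by $H_\chi$ and a basis of $H/H_\chi$ on which $\chi$ is positive, with weight given by $\chi$. Form the $J_\alpha$ for $I^+=I\cap(\Z P)^k$. After translating and increasing $L$, we may assume that $x\in I^+$. This changes $\ell$ by an amount bounded in terms of $L$, which will not affect the argument. List the degrees of weight at most $L$ as $\alpha_1,\dots,\alpha_m$, in decreasing order. Put $\delta=1/(mL^2)$ and $f_j=f+(m-j)\delta|a|^2$. Then $\|x\|_{f_0}\le e\|x\|_f$.

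By Lemma \ref{lead}, the $J_\alpha$ are translates of finitely many submodules of $(\Z H_\chi)^k$, and $H_\chi/K$ has rank less than $n$. Apply the inductive hypothesis to these, with the class $\cF(\kappa/2,\Lambda'+2)$. We obtain $r_0$ and $C'$ such that each $y\in J_{\alpha_j}$ is a sum of elements $y_i\in J_{\alpha_j}$ of diameter at most $r_0$, with $\sum\|y_i\|_{f_{j-1}}\le C'\|y\|_{f_{j-1}}$.

Write $y_i=y_i'h$, where $h\in P$ and $y_i'$ is an element of some $J_\beta$ supported in a fixed finite set of cosets of $K$. Such elements of $J_\beta$ form a $\Z K$-module. Lifting the generators given by Lemma \ref{AR}, we find $y_i'+v_i\in I^+$, where $v_i$ is supported in a fixed finite set of cosets of smaller weight and $\xi(v_i)\ge\xi(y_i')-O(1)$. The pieces $(y_i'+v_i)h$ have diameter at most some $r$ independent of $L$.

Only finitely many differences $a-a'$ occur with $a$ in the support of a $y_i'$ and $a'$ in that of the corresponding $v_i$, and $\chi$ is positive on them. Choose the conical neighbourhood so that $\ell\cdot(a-a')\ge c|\ell|$ for all of them. Then
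$$f_j^h(a')-f_{j-1}^h(a)\le-c|\ell|+O(1+|h|)-\delta|a+h|^2\le-c|\ell|+C_L,$$
where $C_L$ does not depend on $h$. Hence $\|v_ih\|_{f_j}\le\|y_i\|_{f_{j-1}}/2C'$ once $|\ell|$ is large in terms of $L$. So $y$ is the leading component of an element $\tilde y\in I^+$ with
$$\|\tilde y-y\|_{f_j}\le\tfrac12\|y\|_{f_{j-1}},\qquad\mu_f(\tilde y)\le(C'+1)\|y\|_{f_{j-1}}.$$

Put $x^{(0)}=x$ and $x^{(j)}=x^{(j-1)}-\tilde y^{(j)}$, where $y^{(j)}$ is the component of $x^{(j-1)}$ of degree $\alpha_j$. Then $x^{(m)}=0$ and
$$\|x^{(j)}\|_{f_j}\le\|x^{(j-1)}\|_{f_{j-1}}-\tfrac12\|y^{(j)}\|_{f_{j-1}}.$$
Summing gives $\mu_f(x)\le2e(C'+1)\|x\|_f$. This proves Step 1. We also take $r$ large enough for Lemma \ref{crude}.

\medskip\noindent{\it Step 2. For $0<\epsilon<1$ there is $\rho$ with the following property. Let $f\in\cF'$ with $|\nabla f(0)|\le c_0$. In any decomposition of $x$ of cost at most $(1+\epsilon)\mu_f(x)$, the pieces not contained in $|a|\le\rho$ have total norm at most $C_1\|x\|_f+3\epsilon\mu_f(x)$.}

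Write $\mu=\mu_f(x)$ and tile $A$ by cubes of side $L$. A given piece meets more than one cube for only a proportion $O(r/L)$ of the translates of the tiling. So, for $L$ depending only on $\epsilon$ and for a suitable translate, the total norm $b$ of such pieces satisfies $(C_1+1)b\le2\epsilon\mu$.

Let $x_X$ be the sum of the pieces inside the cube $X$. Then $\sum\|x_X\|_f\le\|x\|_f+b$. By (\ref{mono}) and Step 1, $\mu_f(x_X)\le C_1\|x_X\|_f$ for all cubes outside a fixed ball. Let $b'$ be the total norm of the pieces inside these cubes. Decomposing these $x_X$ afresh gives
$$\mu\le(1+\epsilon)\mu-b'+C_1(\|x\|_f+b).$$
Thus $b+b'\le C_1\|x\|_f+3\epsilon\mu$, as required.

\medskip\noindent{\it Step 3. Completion of the proof.}

Let $f\in\cF(\kappa,\Lambda)$ be normalised as above, so that $-c\le f\le\Lambda|a|^2+c$ for a constant $c$. We shall choose $\epsilon$ small and then $R\ge\max(\rho,r)$ large. Put $g=f+\theta_R$. The norms for $f$ and $g$ differ by a factor of at most $e^{\Theta R^2}$, so it is enough to bound $\mu=\mu_g(x)$.

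Put $\beta=C_1\|x\|_g+3\epsilon\mu$. Take a decomposition as in Step 2 for the weight $g$, and let $y$ be the sum of the pieces which meet $|a|\le R$. Then $\mu\le\mu_g(y)+\beta$. Also $y$ agrees with $x$ on $|a|\le R$, while the rest of $y$ lies in $R<|a|\le2R$ and has $g$-norm at most $\beta$.

Let $N=\lceil\Theta R^2\rceil$, $g_j=f+(j/N)\theta_R$ and $\mu_j=\mu_{g_j}(y)$. We have $0\le g_{j+1}-g_j\le1$ everywhere and, for large $R$, $g_{j+1}-g_j\le\epsilon$ on $|a|\le\rho$. Step 2 for the weight $g_j$ therefore gives
$$\mu_{j+1}\le e^{\epsilon}(1+\epsilon)\mu_j+e(C_1\|y\|_{g_j}+3\epsilon\mu_j)\le e^{12\epsilon}\mu_j+3C_1\|y\|_{g_j}.$$
Put $\gamma=\Lambda_0/\Theta$. On $R<|a|\le2R$ we have $\theta_R\ge2\Lambda_0R^2\ge\gamma N$, and so
$$\|y\|_{g_j}\le\|x\|_g+e^{-\gamma(N-j)}\beta.$$
On $|a|\le2R$ we have $g\ge2\Lambda_0|a|^2-c$. So Lemma \ref{crude} gives
$$\mu_0\le C_2(\|x\|_g+e^{-\gamma N/2}\beta),$$
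with $C_2$ independent of $\epsilon$ and $R$. If $12\epsilon\le\gamma/2$, these three inequalities yield
$$\mu_g(y)=\mu_N\le C(R)\|x\|_g+C_3\beta,\qquad C_3=C_2+\frac{3C_1}{1-e^{-\gamma/2}}.$$
Choose $\epsilon$ so that also $3(C_3+1)\epsilon\le\frac12$. Then $\mu\le\mu_g(y)+\beta$ bounds $\mu$ by a fixed multiple of $\|x\|_g$.
\end{proof}

\section{Opposite characters and free subgroups}

We keep the notation of Section 3, now with $\xi$ a stable character. Such a character is $H$-invariant, and $H/K$ is free abelian because $K$ is the radical of $\omega$ in $H$.

\begin{thm}\label{parab}
Suppose that $U$ generates the module $M$ and $U\not\subseteq UK_+$. Then, for every $\kappa>0$,
$$U\{h\in H:\xi(h)\ge\kappa|h|^2\}\ne M.$$
\end{thm}
\begin{proof}
Suppose that equality holds. Multiplying by elements of $K$ shows that $U\{h:\xi(h)\ge\kappa|h|^2+t\}=M$ for every $t$. Let $I$ be the kernel of the map $(\Z H)^k\to M$ which takes the basis elements $e_i$ to generators of $U$. Take $\Lambda_0,C_0$ from Lemma \ref{crude} with $\Lambda=0$. The functions $f=\frac\kappa2|a|^2+\theta_R$ lie in a single class, so Proposition \ref{est} gives $r$ and $C$ independent of $R$.

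Fix $R\ge r$. By our assumption there is $y$ with $e_i-y\in I$ and $\|y\|_f\le1/R$. Decompose $e_i-y$ at cost at most $3C$, and let $x$ be the sum of the pieces which meet $|a|\le R$. Since $f\ge2\Lambda_0|a|^2$ on $|a|\le2R$,
$$\|x-e_i\|_{\Lambda_0}\le1/R+3Ce^{-\Lambda_0R^2}.$$
By Lemma \ref{crude} there is $x'\in I$, supported in $K$, with
$$\|x'-e_i\|_0\le(1+C_0)\|x-e_i\|_{\Lambda_0}.$$
For large $R$ this is less than $1$, so $x'-e_i$ is supported in $K_+$. Hence $U\subseteq UK_+$, a contradiction.
\end{proof}

\begin{lemma}\label{sep}
Let $\pm\xi\in\Delta(M)$. Suppose either that $K=H$, or that $M$ has no top pair and $\omega$ is non-degenerate on $A_\R$. Then for each sufficiently large $U$ there is $f\colon A\to\R$ such that neither $U\{h:\xi(h)\ge f(h)\}$ nor $U\{h:\xi(h)\le f(h)\}$ equals $M$.
\end{lemma}
\begin{proof}
Take $U$ which generates $M$ and satisfies the hypothesis of Theorem \ref{parab} for both $\xi$ and $-\xi$. If $K=H$, take $f=0$.

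Otherwise let $T$ be the set of unit vectors $a$ for which the character $\omega(\cdot,a)$ is not positive throughout any relation. This set is compact. It is disjoint from $-T$, since $\omega$ is non-degenerate and there is no top pair. Choose a smooth odd function $\eta$ on the unit sphere, with $|\eta|\le1$, which equals $1$ on an open neighbourhood $\mathcal O$ of $T$. Put $f(a)=\kappa|a|^2\eta(a/|a|)$.

By compactness and (\ref{bch}), there are a finite family of relations and $c,\rho>0$ with the following property. If $|h|\ge\rho$ and $h/|h|\notin\mathcal O$, then some $S$ in the family has $\xi(sh)-\xi(h)\ge c|h|$ for all $s\in S$. For small $\kappa$, both $\xi-f$ and $\xi-\kappa|\cdot|^2$ then increase by at least $c\rho/2$ on passing from $h$ to $sh$.

Any $h$ with $f(h)+2\kappa\rho^2\le\xi(h)<\kappa|h|^2$ has $|h|\ge\rho$ and $h/|h|\notin\mathcal O$. Since $Uh\subseteq USh$, induction on $\kappa|h|^2-\xi(h)$ gives
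$$U\{h:\xi(h)\ge f(h)+2\kappa\rho^2\}\subseteq U\{h:\xi(h)\ge\kappa|h|^2\}.$$
The right side is proper by Theorem \ref{parab}. Translating by an element of $K$ shows that $U\{h:\xi(h)\ge f(h)\}$ is proper. The same argument applies to $-\xi$, with $-T$ and $-f$ in place of $T$ and $f$.
\end{proof}

\begin{prop}\label{free}
If $G$ has a small cover, then $M$ has no top pair. Nor is there a stable character $\xi$ with $\pm\xi\in\Delta(M)$ whose form $\omega$ is non-degenerate on $A_\R$.
\end{prop}
\begin{proof}
It is enough to obtain a contradiction from the conclusion of Lemma \ref{sep}, first for $K=H$ and then in general. Let $\Phi/\mathcal R$ be a small cover, of type $FP_2$ over $\Bbbk$, with $\Phi$ free of finite rank. There is a finite set of relators whose normal closure $\mathcal R_1$ satisfies $H_1(\mathcal R/\mathcal R_1;\Bbbk)=0$. Let $E\subseteq H$ be the finite set of images of their terminal segments, including $1$.

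Consider the Cayley graph of $H$ with edges from $h$ to $xh$, where $x$ is a generator of $\Phi$. Its fundamental group is the inverse image $\Phi_M$ of $M$. A word $w\in\Phi_M$ and a vertex $h$ give a loop with vertex set $\Sigma h$, where $\Sigma$ is the set of terminal segments of $w$. We call $\bar wh\in M$ the {\it value} of the loop, where $\bar w$ is the image of $w$ in $M$.

Put $K_0=\ker\xi$, and let $\tilde K_0\le G$ be finitely generated with image $K_0$. Choose $\tilde k\in G$ with image $k\in K_+$. Take $U_0$ large enough for Lemma \ref{sep}, and so large that $\tilde K_0\cap M\le U_0K_0$ and that the subgroup $W=\tilde K_0\cdot(U_0K_0)$ contains $\tilde K_0^x$ and $[x,\tilde k^{\pm1}]$ for every letter $x$. This is possible because $K_0$ is normal and finitely presented and $[H,K]\le K_0$.

By induction on length, $W^v\le\tilde K_0\cdot(U_0\Sigma K_0)$ for each terminal segment $v$ of $w$. The commutator $[\bar w,\tilde k^{\pm1}]$ is a product of elements $[x,\tilde k^{\pm1}]^v$ and lies in $M$. Therefore
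\begin{equation}\label{push}
\bar w(k^{\pm1}-1)\in U_0\Sigma K_0 .
\end{equation}

Apply Lemma \ref{sep} to $U=U_0E$, and put
$$\Omega_1=E\{h:\xi(h)\ge f(h)\},\qquad\Omega_2=E\{h:\xi(h)\le f(h)\}.$$
Each loop given by one of the chosen relators lies in $\Omega_1$ or in $\Omega_2$. The groups $C_i=M/U_0\Omega_i$ are not finitely generated, because $M$ is the ascending union of the proper subgroups $U_0\Omega_1k^{-j}$, and also of the $U_0\Omega_2k^j$.

A loop in $\Omega_1$ has value in $U_0\Omega_1$. Indeed, by (\ref{push}) its value $\bar wh$ is congruent modulo $U_0\Omega_1$ to $\bar wk^jh$ for every $j\ge0$, and the latter lies in $U_0\Omega_1$ for large $j$. The same holds for $\Omega_2$, using $k^{-1}$.

Extend a maximal forest in $\Omega_i$ to a maximal tree. We obtain a $C_i$-valued $1$-cochain $\alpha_i$ which vanishes on the edges within $\Omega_i$ and whose sum around any loop is the image of its value. Label each positively oriented edge $e$ by $\alpha_1(e)\alpha_2(e)\in C_1*C_2$. Around a relator loop one of the $\alpha_i$ vanishes identically and the other has sum zero. So multiplication of labels defines a homomorphism
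$$\Phi_M/\mathcal R_1\longrightarrow C_1*C_2,$$
whose image $Q$ projects onto each $C_i$.

The image of $\mathcal R/\mathcal R_1$ lies in the kernel of $C_1*C_2\to C_1\times C_2$, which is free. This image has trivial first homology over $\Bbbk$, and so is trivial. Thus $Q$ is a quotient of a subgroup of the cover. It is neither finitely generated nor conjugate into a factor. By Kurosh's theorem it has a non-abelian free subgroup, and hence so does the cover. This is the required contradiction.
\end{proof}

\section{Tame modules and finite presentations}

Fix $U$ which generates $M$, a free group $\Phi$ of finite rank mapping onto $G$, and a finite set $\cU$ of words representing generators of $U$. We consider groups $\Gamma$ with $\Phi\twoheadrightarrow\Gamma\twoheadrightarrow G$. A statement holds {\it eventually} if it holds in all such $\Gamma$ that satisfy some finite set of relators of $G$.

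Let $Y$ be a normal subgroup of $H$, given with a finite set $\cY$ of words representing generators. Let $V\le\Gamma$ be generated by the conjugates of $\cU$ under $\langle\cY\rangle$, and let $\mathcal N$ be its normaliser. Call $g\in\Gamma$ {\it good} if $[V,V^g]=1$. Multiplication by $\mathcal N$ on either side preserves goodness. We say that $Y$ is {\it controlled} if each word is eventually good.

Suppose that $Y$ is controlled. A word whose image in $H$ lies in $Y$ is eventually a product of elements of $\langle\cY\rangle$ and finitely many conjugates of elements of $\cU^{\pm1}$. So it eventually lies in $\mathcal N$.

Now let $S\subseteq H/Y$ be a relation modulo $Y$, that is, a finite set with $U\subseteq UYS$, and represent its elements by words. Eventually $\langle V^s:s\in S\rangle$ contains $\cU$. Eventually it is also normalised by $\cY$, since each $sys^{-1}$ lies in $\mathcal N$, and so it contains $V$. Hence, eventually,
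\begin{equation}\label{rule}
g\text{ is good if all of }Sg\text{ is good, or if all of }gS^{-1}\text{ is good.}
\end{equation}
Accordingly, we say that $h\in H/Y$ is {\it derivable} from $T$ if it lies in the least set which contains $T$ and which contains $g$ whenever it contains $Sg$ or $gS^{-1}$ for some relation $S$. A derivation is a finite tree with leaves in $T$. It remains a derivation after multiplication by a central element.

\begin{lemma}\label{layer}
Let $Y\le X$ be normal in $H$, with $\bar X=X/Y$ free abelian and central in $H/Y$. Suppose that there is a finite set $B\subseteq H/Y$ such that
\begin{enumerate}
\item all of $H/Y$ is derivable from $B\bar X$ using a finite family of relations;
\item for each non-zero character $\xi$ of $\bar X$, the elements of $B$ are derivable from $B\{x\in\bar X:\xi(x)<0\}$.
\end{enumerate}
If $Y$ is controlled then so is $X$.
\end{lemma}
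\begin{proof}
Identify $\bar X$ with $\Z^d$, and let $t_1,\dots,t_d$ be words representing a basis. We use $\cY$ and the $t_i$ as generators of $X$. A word in the $t_i^{\pm1}$ is {\it monotone} if no $t_i$ occurs with both signs. Its norm is the Euclidean norm of its image in $\Z^d$. Proper terminal segments of a monotone word have smaller norm.

By compactness, finitely many of the derivations in (2) serve for all $\xi$. Let $\cS$ be the finite family of relations used in these and in (1). Start from a derivation given by (1), and apply those of (2) repeatedly to its leaves. This shows:
\begin{equation}\label{desc}
\parbox{11cm}{each $h\in H/Y$ has a finite list of derivations using $\cS$ such that, for every $x\in\Z^d$ of large enough norm, one of them has only leaves $be$ with $b\in B$, $e\in\Z^d$ and $|x+e|<|x|$.}
\end{equation}

Fix a word $w_0$. Let $\mathcal C$ consist of the words $[t,t']$, $[t,s^{-1}]$, $[t,w_0^{-1}]$, $y$ and $y^t$, where $t,t'$ run through the $t_i^{\pm1}$, $s$ through the elements of members of $\cS$, and $y$ through $\cY$. These words all map into $Y$. Choose $L$ so that $w_0$ and representatives of $B$ have length at most $L$, and so that eventually $\mathcal C\subseteq\langle\cY,W\rangle$. Here $W$ is generated by the $\cU^w$ with $w$ of length at most $L$.

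For a monotone word $\tau$, induction on length gives
$$\mathcal C^\tau\subseteq\langle\cY,W^{\tau'}:\tau'\text{ a terminal segment of }\tau\rangle.$$
So $\mathcal C^\tau\subseteq\mathcal N$ if $w\tau'$ is good for all such $w$ and $\tau'$.

We claim that, eventually, $w\tau$ is good for all $w$ of length at most $L$ and all monotone $\tau$. We use induction on the norm of $\tau$. Since $Y$ is controlled, we may assume that the image $x$ of $\tau$ is large enough for (\ref{desc}) to apply to every such $w$.

By induction, $\mathcal C^{\tau'}\subseteq\mathcal N$ for all monotone $\tau'$ of smaller norm. Interchanging adjacent letters of $\tau$ multiplies it on the right by some $[t,t']^{\tau'}$. Also $\tau s^{-1}=s^{-1}\tau[\tau,s^{-1}]$, and $[\tau,s^{-1}]$ is a product of elements $[t,s^{-1}]^{\tau'}$. In both cases $\tau'$ is a proper terminal segment. Hence, for any $g\in\Gamma$, the goodness of $g\tau$ does not depend on the order of the letters of $\tau$, and $g\tau s^{-1}$ is good exactly when $gs^{-1}\tau$ is. By (\ref{rule}), it follows that $g\tau$ is good if all of $Sg\tau$, or all of $gS^{-1}\tau$, is good.

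Take the derivation of the image of $w$ given by (\ref{desc}), and carry it out on words. It remains to prove that $w'\tau$ is good for each leaf $w'$. The leaf belongs to a finite list independent of $\tau$, and has image $be$ with $|x+e|<|x|$. Rearrange $\tau$ as $\tau_1\tau_2$, so that $x+e$ is represented by a monotone word $\tau_1'\tau_2$ and the lengths of $\tau_1,\tau_1'$ are bounded in terms of $e$. Then $w'\tau_1(b\tau_1')^{-1}$ is one of finitely many words mapping into $Y$, so we may assume that it lies in $\mathcal N$. Since $b\tau_1'\tau_2$ is good by induction, the claim follows.

Now $\mathcal C^\tau\subseteq\mathcal N$ for every monotone $\tau$. By induction on length, multiplying on the left, each element of $\tilde X=\langle\cY,t_1,\dots,t_d\rangle$ lies in $\tau\mathcal N$ for some monotone $\tau$. Taking inverses, it also lies in some $\mathcal N\tau$. Thus all of $w_0\tilde X$ is good. Finally, $\tau w_0=[\tau^{-1},w_0^{-1}]w_0\tau$ and the commutator lies in $\mathcal N$. So all of $\tilde Xw_0\tilde X$ is good. This says that $w_0$ is good when $X$ replaces $Y$.
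\end{proof}

\begin{thm}\label{suff}
If $M$ is tame then $G$ is finitely presented.
\end{thm}
\begin{proof}
We may assume that $H_0=H$. Let $Y/\gamma_3(H)$ and $Z/H'$ be the torsion subgroups of $H/\gamma_3(H)$ and $H/H'$. Then $\bar H=H/Y$ is torsion-free, and $\bar Z=Z/Y$ is central in it. By (T1) we can choose $U$ to be $Y$-invariant. For $Y$, the group $V$ is then eventually $\langle\cU\rangle$, and so $Y$ is controlled.

We apply Lemma \ref{layer} to $Y\le Z$. Give $(H/Z)\otimes\R$ a Euclidean norm. By (\ref{top}), if the image of $h$ in $H/Z$ is large then, for some $S\in\cS_0$, all elements of $Sh$ or all elements of $hS^{-1}$ have smaller image. So condition (1) holds for some finite $B$.

For condition (2), let $\xi$ be a non-zero character of $\bar Z$, and extend it to $\bar H$ as in (\ref{bch}). Let $K$ be the radical of $\omega$ in $\bar H$. Write the image of $h$ in $(H/Z)\otimes\R$ as $p_1+p_2$, with $p_1$ in the span of $K$ and $p_2$ orthogonal to it. For $0<\delta\le1\le N$ put
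$$\lambda(h)=\delta|p_1|^2+N|p_2|^2,\qquad v=2\delta p_1+2Np_2,\qquad\phi=\xi+\lambda.$$
A {\it step} from $h$ is the passage to $Sh$ or $hS^{-1}$ for a relation $S$.

A step using $\cS_0$ changes $\xi$ by $O(1+|p_2|)$, which is $O(1+|v|/N)$. By (\ref{top}), one such step decreases $\lambda$ by at least $c|v|-O(N)$. So we can fix $N$, and then $\rho$, independently of $\delta$, so that when $|v|\ge\rho$ some step decreases both $\lambda$ and $\phi$ by at least $1$.

Suppose that $|v|\le\rho$. The formula $\xi_v(s)=\xi(s)+v\cdot s$ defines a stable character on $K$, and for $s\in K$ we have
$$\phi(sh)-\phi(h)=\xi_v(s)+\delta|s|^2,\qquad\phi(hs^{-1})-\phi(h)=-\xi_v(s)+\delta|s|^2.$$
By (T2) there is a relation in $K$ on which $\xi_v$ is strictly positive or strictly negative. By compactness, finitely many relations serve for all $|v|\le\rho$, with a uniform margin. Fix $\delta$ small. Then from every $h$ there is a step which decreases $\phi$ by a fixed positive amount.

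Let $T$ be the set derivable from $B\{z\in\bar Z:\xi(z)<0\}$. The elements with $|v|\le\rho$ form finitely many cosets of $\bar Z$. So by (1), and central translation, there is $t$ such that $T$ contains those of them with $\phi\le t$. By induction on $\lambda$, the set $T$ contains all $h$ with $\phi(h)\le t$. By induction on $\phi$, it is the whole of $\bar H$. Thus (2) holds and $Z$ is controlled.

Next apply Lemma \ref{layer} to $Z\le H$, with $B=\{1\}$. Condition (1) is trivial and (2) follows from (\ref{top}). So $H$ is controlled, and the corresponding group $V$ is eventually abelian. Eventually also $\Gamma=\langle\cY,\cU\rangle$, where $\cY$ now generates $H$, and $\Gamma/V=H$. Hence $G$ is a quotient of a finitely presented abelian-by-polycyclic group. By the maximal condition on normal subgroups, $G$ is finitely presented.
\end{proof}

\section{Quantum tori and the main theorem}

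The form of a stable character has no rational vector in its radical, but it may still be degenerate over $\R$. We use the structure of quantum tori to exclude this.

\begin{lemma}\label{hol}
Let $Z$ be central in $H$, with $A=H/Z$ free abelian of rank $n$. Let $N$ be a finitely generated module which is prime over $Z$ and has no top pair. Then $\widehat N$ is impervious and $2\dim\widehat N\le n$.
\end{lemma}
\begin{proof}
Suppose that $\widehat N$ contains a module induced from a non-zero $FB$-module, where $B$ has infinite index. Choose a non-zero $u\in N$ in that $FB$-module, and a non-zero character $\chi$ of $A$ vanishing on $B$. Then $U=\Z u$ shows that $\pm\chi\in\Delta(N)$, a contradiction.

Let $U$ generate $N$, and let $V_m$ be the $F$-span of the $Uh$ with $|h|\le m$. Then $V_m\otimes_FV_m$ is spanned by spaces $Ug\otimes Uh$. If the distance between $g$ and $h$ in $A$ is large, (\ref{top}) allows us to replace $g$ by $Sg$, or $h$ by $Sh$, and so reduce the distance by a fixed amount. After $O(m)$ steps we reach pairs at bounded distance, of which there are $O(m^n)$ modulo $Z$. Thus $(\dim_FV_m)^2=O(m^n)$.
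\end{proof}

\begin{prop}\label{nec}
If $G$ has a small cover and $H_0$ satisfies {\rm(T1)}, then $H_0$ satisfies {\rm(T2)}.
\end{prop}
\begin{proof}
We may assume that $H_0=H$. Let $\xi\in\Delta(M)$ be stable. By Proposition \ref{free}, it is enough to show that the radical of $\omega$ on $(H/K)\otimes\R$ is rational, and hence zero.

By (T1) and Lemma \ref{delta}, there are a subgroup $H_1$ of finite index and an $H_1$-subquotient $N$ of $M$ such that $\xi|_{K\cap H_1}\in\Delta(N)$ and $H_1$ acts on $N$ through a group $\bar H$ of class at most two. Choose these with $h(\bar H)$ minimal, and shrink $H_1$ so that $\bar H$ is torsion-free. Let $Z$ be the centre of $\bar H$. By Lemma \ref{delta} we may replace $N$ by a factor which is prime over $Z$. By minimality, $\bar H$ still acts faithfully. So $Z$ embeds in $F^\times$, and $F(\bar H/Z)$ has centre $F$.

Proposition \ref{free}, applied to $H_1$, shows that $N$ has no top pair. By Lemma \ref{hol}, Proposition \ref{qt}(3) applies. Let $q_i$ generate the commutators in $A_i$, and let $\omega_i$ be the corresponding non-degenerate integral form on $A_i$.

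The character $\xi$ vanishes on each element of $K\cap H_1$ which acts trivially on $N$, since otherwise $U=Uk$ for some $k$ with $\xi(k)>0$ and every $U\le N$. So on $H_1$ the form $2\omega$ is pulled back from the orthogonal sum of the forms $\xi(q_i)\omega_i$. The radical of this sum is spanned by the $A_i$ with $\xi(q_i)=0$. It is therefore rational, and so is the radical of $\omega$.
\end{proof}

The next argument is a dimension count in the spirit of \cite{Br}. It needs finite presentation only for certain proper quotients of $G$.

\begin{prop}\label{class}
If $H$ is nilpotent and $G$ has a small cover, then some subgroup of finite index in $H$ satisfies {\rm(T1)}.
\end{prop}
\begin{proof}
We use induction on $h(H)$, and may assume that $H$ is torsion-free. Suppose that the conclusion fails for $M$. Passing to a quotient, we may assume that it holds for all proper quotients of $M$. Then it fails for every non-zero submodule.

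Let $Z$ be the centre of $H$. If $r\in\Z Z$ has non-zero kernel on $M$, then $Mr$ is both a submodule and a proper quotient, and so is zero. Thus $M$ is prime over $Z$. If some $1\ne z\in Z$ acted trivially, we could enlarge $M$ by a lift of $z$ and use induction. So $Z$ embeds in $R^\times$. Each maximal ideal $\m$ of $R$ has finite index and is therefore non-zero. Hence $G/M\m$ is finitely presented, by Proposition \ref{nec} and Theorem \ref{suff}.

Let $Z_2$ be the second centre of $H$. We claim that $\widehat M$ is torsion-free over $F(B_1/Z)$ whenever $B_1$ is abelian and $Z\le B_1\le Z_2$. If not, choose a non-zero ideal $\mathfrak p$ of this commutative ring which is maximal among annihilators of non-zero elements, and let it annihilate $0\ne u\in M$. The group $H$ scales the basis elements of $F(B_1/Z)$ by homomorphisms $H\to F^\times$ which remain distinct on subgroups of finite index. Since $\mathfrak p$ contains no unit, its stabiliser has infinite index. As $H$ is nilpotent, a non-zero character $\chi$ of $H$ vanishes on this stabiliser. The subspaces annihilated by the distinct conjugates of $\mathfrak p$ form a direct sum. So $\Z u$ shows that $\pm\chi\in\Delta(M)$, contrary to Proposition \ref{free}.

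Let $C$ be the centre of $Z_2$; it contains $Z_2\cap H'$, since $[Z_2,H']=1$. Localise a finitely generated $Z_2$-submodule of $\widehat M$ at the non-zero elements of $F(C/Z)$. By the claim and Proposition \ref{qt}(1), the result has dimension at least $\frac12\rk(Z_2/C)$. So $M$ contains a free $R(B_2/Z)$-module, where $C\le B_2\le Z_2$ and $2\rk(B_2/C)\ge\rk(Z_2/C)$. By Proposition \ref{nil}(1), some $N=M/M\m$ contains a free $(R/\m)(B_2/Z)$-module. Let $p$ be the characteristic of $R/\m$.

Choose $H_1$ of finite index so that $Z\cap H_1$ acts trivially on $N$ and $\gamma_3(H_1)$ acts nilpotently. The group $Q=H_1/(Z\cap H_1)$ is torsion-free, and its centre $B$ is the image of $Z_2\cap H_1$. Let $D$ be the image of $B_2\cap H_1$. Then $B\cap Q'\le D$, and $N$ contains a copy of $\Fp D$. No non-trivial element of $D$ acts nilpotently on this copy. So $\gamma_3(Q)\cap B=1$, whence $\gamma_3(Q)=1$ and $Q'\le D$. Since $H$ has class greater than two, $C\ne Z$. Therefore
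$$2\rk D\ge\rk B+\rk(C/Z)>\rk B.$$

Take a series of $N$ with factors prime over $B$. Some factor $N_1$ is not $\Fp D$-torsion, so $\Fp D$ embeds in its field $F_1$. As $Q'\le D$, the crossed product $F_1(Q/B)$ has centre $F_1$. By Lemma \ref{hol} and Proposition \ref{qt}(2), $\widehat N_1$ is not torsion over some subgroup of $Q/B$ of at least half the rank. Let $X$ be generated by $D$ and lifts of a basis of this subgroup. Then $N_1$ contains a copy of $\Fp X$, and $2h(X)>h(Q)$.

However, $N\wedge N=H_2(N;\Z)$ is a finitely generated module, because $G/M\m$ is finitely presented. Since $N$ has exponent $p$, the same is true of $N_1\wedge N_1$. This contradicts Proposition \ref{nil}(2).
\end{proof}

\begin{thm}\label{main}
Let $G$ be finitely generated, with an abelian normal subgroup $M$ such that $H=G/M$ is polycyclic. Then $G$ is finitely presented if and only if $M$ is tame. Suppose further that $H$ is nilpotent, or that some subgroup of finite index in $H$ satisfies {\rm(T1)}. Then these conditions are also equivalent to $G$ being of type $FP_2$ over some non-zero commutative ring, and to $G$ having a small cover.
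\end{thm}
\begin{proof}
Tameness implies finite presentation by Theorem \ref{suff}. Finite presentation implies $FP_2$, and a soluble group of type $FP_2$ is a small cover of itself. Under the further hypothesis, a small cover gives tameness by Propositions \ref{nec} and \ref{class}.

Finally, let $G$ be finitely presented. By \cite{BRW} and \cite{Br}, it has a normal subgroup $G_0$ of finite index with $\gamma_3(G_0)$ nilpotent. This nilpotent normal subgroup acts nilpotently on $M$. So the image of $G_0$ in $H$ satisfies (T1), and Proposition \ref{nec} applies.
\end{proof}

The proof shows that tameness can be tested on any $H_0$ which satisfies (T1). It also follows that finite presentation depends only on the module $M$, and not on the extension.

\begin{coroll}\label{conj}
Let $G$ be an extension of an abelian group by a torsion-free nilpotent group of class two, in which any two non-trivial normal subgroups intersect non-trivially. If $G$ is a quotient of a finitely presented group without non-abelian free subgroups, then the Fitting quotient of $G$ is virtually a central product of Heisenberg and cyclic groups.
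\end{coroll}
\begin{proof}
By Theorem \ref{main}, $G$ is finitely presented. In that case the conclusion is Corollary 5.5 of \cite{BG}.
\end{proof}

We end with an example. Let $H=\langle x,y\rangle$ be the Heisenberg group, with $z=[x,y]$, and let $q$ be a non-zero rational number. Let $M$ be the cyclic module over $\Z[q^{\pm1}]H$ with relators $z-q$ and $1+x-y$; it has elements of infinite order. The stable characters are the non-zero characters of $H$ and of $\langle z\rangle$. A character of $H$ in $\Delta(M)$ takes its minimum on $\{1,x,y\}$ at least twice, so there is no top pair. A character of $\langle z\rangle$ with $\xi(z)>0$ lies in $\Delta(M)$ exactly when $q^{-1}\notin\Z[q]$, and its negative does so exactly when $q\notin\Z[q^{-1}]$.

Thus an extension of $M$ by $H$ is finitely presented if and only if $q$ or $q^{-1}$ is an integer; for split extensions with $q$ an integer see \cite{RS} and \cite{Str}. When $q=2/3$, every finitely presented group mapping onto such an extension has a non-abelian free subgroup, although no character of $H$ detects this.

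\end{document}
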